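\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\np}{\mathrm{np}}
\newcommand{\PSPACE}{\textup{PSPACE}}

\title{Scheduling Weighted Exponential Jobs on Two Machines\\ is PSPACE-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of a classical problem of stochastic scheduling: minimizing the expected total weighted completion time of independent, exponentially distributed jobs on identical parallel machines. Simple priority rules are optimal on one machine, or under equal weights. We prove that under general weights the problem is \PSPACE-complete for every fixed number $m\ge2$ of machines, with or without preemption. On two machines, it is \PSPACE-hard even to find the jobs that an optimal policy starts first. The proof uses instances with two time scales, in which many policies have the same cost to first order. An asymptotic analysis identifies the second-order term of the optimal cost as the value of a discrete decision problem, and this problem encodes quantified subset sum.
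\end{abstract}

\textbf{MSC (2020):} 90B36, 68Q17, 90C40, 60J27.

\section{Introduction}
In stochastic scheduling, the processing time of a job is revealed only when the job is completed. A solution is therefore a policy, which decides what to process next in view of what has happened so far. A central problem is to minimize
\begin{equation}\label{objective}
\E\Big[\sum\nolimits_j w_jC_j\Big]
\end{equation}
on $m$ identical machines, where $w_j$ is the weight of job $j$ and $C_j$ is its completion time.

The classical model takes the processing times to be independent and exponential, with rates $\mu_j$. Several of its special cases have simple solutions. On one machine, it is optimal to process the jobs in decreasing order of $w_j\mu_j$ (the WSEPT rule); see Rothkopf \cite{R66}. On any number of machines, the same rule is optimal under equal weights, as shown by Weiss and Pinedo \cite{WP80} and by Bruno, Downey, and Frederickson \cite{BDF81}. K\"ampke \cite{K87} extended this to the case where jobs with larger rates have larger weights. Under general weights, however, WSEPT is not optimal. Its worst-case ratio is at least $1.243$ and at most $4/3$; see \cite{JSU13} and \cite{JS18}. This leaves a basic question: can an optimal policy for general weights be computed efficiently?

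To our knowledge, neither a polynomial-time algorithm nor any hardness result, even NP-hardness, has been obtained for this model. The deterministic problem is NP-hard on two machines \cite{BCS74}, but it is not a special case of the exponential one. Nor is it a reliable guide, since exponential processing times often make hard problems easy. Makespan minimization on parallel machines is one example \cite{BDF81}, and Pinedo \cite{P83} gives several others.

In this paper, we show that the exponential problem is \PSPACE-complete for every fixed $m\ge2$, whether or not preemption is allowed (Theorem~\ref{thm:value}). The difficulty is not confined to evaluating the optimal cost. On two machines, it is \PSPACE-hard to find an optimal decision at time $0$ (Theorem~\ref{thm:action}). Hence, unless $\mathrm P=\PSPACE$, no efficiently computable priority rule, static or dynamic, is optimal in general.

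Specifically, we consider a sequence of long jobs with almost equal means, together with a set of short jobs. Each short job may be inserted between two long ones, or left until the end. The weights are tuned so that all these choices are equally good to first order. We show that the second-order term of the optimal cost is the value of a discrete problem driven by fair coin tosses, each toss recording which of two long jobs finishes first; see Theorem~\ref{thm:expansion}. The terminal cost of this problem is quadratic in the total size of the short jobs left over. This allows us to impose a subset-sum equation, in which the tosses set the universal variables and the scheduler sets the existential ones; see Proposition~\ref{prop:gap}.

The closest earlier work is that of Moseley, Pruhs, Uetz, and Zhou \cite{MPUZ26}. They prove that computing the optimal nonpreemptive cost is \#P-hard for two-point distributions and equal weights. Hwang \cite{H26} adapts their construction to Bernoulli jobs on two machines. These results do not cover exponential jobs. Moreover, a greedy rule is optimal on the instances of \cite{MPUZ26}, so the difficulty there lies in evaluating a policy and not in finding it. \PSPACE-hardness is known for scheduling models with precedence-type constraints \cite[Theorem 19.7]{P94}, and for restless bandits \cite{PT99}. In those models the input contains a graph or a transition structure, in which a computation can be encoded. Here, a job is described by two numbers, and jobs interact only by competing for the machines.

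Our proof uses several known ideas. The quadratic cost of jobs whose weights equal their lengths goes back to Eastman, Even, and Isaacs \cite{EEI64}. Replacing a universal player by coin tosses is due to Papadimitriou \cite{P85}. Quantified subset sum was shown to be \PSPACE-complete by Travers \cite{T06}, and has been applied to Markov decision processes by Haase and Kiefer \cite{HK15}, among others.

Section~\ref{sec:setup} describes the model, and Section~\ref{sec:results} states the main results. Section~\ref{sec:twoscale} constructs the two-scale instances and expands their optimal cost. Section~\ref{sec:discrete} analyzes the discrete problem and proves the main results. Section~\ref{sec:conclusions} discusses what remains open. The asymptotic estimates and two auxiliary reductions are proved in the appendices.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Setup and Definitions}\label{sec:setup}
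An instance consists of a finite set $\cJ$ of jobs, with rates $\mu_j>0$ and weights $w_j>0$. These are rational numbers written in binary. All jobs are available at time $0$, and there are $m$ identical machines. For a set $X$ of jobs, we write $w(X):=\sum_{j\in X}w_j$, and similarly for other job parameters. We abbreviate $X\setminus\{j\}$ to $X-j$.

Let $X_t$ be the set of jobs unfinished at time $t$. A {\it policy} is a predictable process $J_t\subseteq X_{t-}$ with $|J_t|\le m$, which specifies the jobs in process. Job $j$ is completed with intensity $\mu_j1_{\{j\in J_t\}}$. A policy is {\it nonpreemptive} if each job, once started, stays in process until it is completed. Machines are allowed to idle. The cost \eqref{objective} equals $\E\int_0^\infty w(X_t)\,dt$. Given $X_0=X$, let $V(X)$ be its infimum over all policies, and let $V^\np(X)\ge V(X)$ be its infimum over nonpreemptive policies.

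For a function $\Psi$ on the subsets of $\cJ$, define
\[
D_j\Psi(X):=\mu_j\big(\Psi(X)-\Psi(X-j)\big)\quad\hbox{and}\quad
\cR\Psi(X,J):=w(X)-\sum_{j\in J}D_j\Psi(X).
\]
We call $\cR\Psi$ the {\it residual} of $\Psi$. Consider a policy with finite cost. As the weights are positive, its last completion time is integrable. For any stopping time $\sigma$ not exceeding that time, Dynkin's formula gives
\begin{equation}\label{Dynkin}
\E\bigg[\int_0^\sigma w(X_t)\,dt+\Psi(X_\sigma)\bigg]=\Psi(X_0)+\E\int_0^\sigma\cR\Psi(X_t,J_t)\,dt.
\end{equation}
We will often combine this with
\begin{equation}\label{time}
\E\int_0^\infty1_{\{j\in J_t\}}\,dt=1/\mu_j,\quad\forall j\in X_0.
\end{equation}

It is well known that decisions need only be taken at time $0$ and at completion times; see \cite{WP80} and \cite{MRW85}. More precisely, $V(\emptyset)=0$ and, for $X\ne\emptyset$,
\begin{equation}\label{Bellman}
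V(X)=\min_{J\subseteq X,\ 1\le|J|\le m}\Gamma(X,J),\quad\hbox{where}\quad
\Gamma(X,J):=\frac{w(X)+\sum_{j\in J}\mu_jV(X-j)}{\mu(J)}.
\end{equation}
Without preemption, the state also records the set $Y$ of jobs already in process. Then $V^\np(X)=V^\np(X,\emptyset)$, where $V^\np(\emptyset,\emptyset)=0$ and
\begin{equation}\label{Bellman np}
V^\np(X,Y)=\min_{Y\subseteq J\subseteq X,\ 1\le|J|\le m}\frac{w(X)+\sum_{j\in J}\mu_jV^\np(X-j,J-j)}{\mu(J)}.
\end{equation}
In both cases, choosing a minimizer in each state yields an optimal policy.

\begin{definition}\label{def:action}
An optimal first action is a minimizer $J$ in \eqref{Bellman} for $X=\cJ$ if preemption is allowed, and a minimizer in \eqref{Bellman np} for $(X,Y)=(\cJ,\emptyset)$ otherwise.
\end{definition}

\begin{remark}\label{rem:action}
In either model, an optimal first action $J$ satisfies $\Gamma(\cJ,J)\le V^\np(\cJ)$. This follows from \eqref{Bellman}, \eqref{Bellman np}, and $V(X)\le V^\np(X,Y)$.
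\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Main Results}\label{sec:results}
Our first result concerns the optimal cost.

\begin{theorem}\label{thm:value}
Fix $m\ge2$. Given an instance and a rational number $z$, deciding whether $V(\cJ)\le z$ is \PSPACE-complete under polynomial-time many-one reductions. The same holds for deciding whether $V^\np(\cJ)\le z$.
\end{theorem}

This alone would not rule out an optimal policy that is easy to execute but hard to evaluate. Our second result does.

\begin{theorem}\label{thm:action}
Let $m=2$. With or without preemption, computing an optimal first action is \PSPACE-hard. More precisely, from a closed quantified Boolean formula one can construct in polynomial time an instance and two distinct sets of jobs $J_{\rm true}$ and $J_{\rm false}$ with the following property. In both models, the unique optimal first action is $J_{\rm true}$ if the formula is true, and $J_{\rm false}$ otherwise.
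\end{theorem}

Both theorems are proved in Section~\ref{subsec:proofs}.

\begin{remark}
The decision version of the deterministic problem belongs to \textup{NP}. Thus, unless $\mathrm{NP}=\PSPACE$, exponential processing times make the objective \eqref{objective} strictly harder to minimize. For the makespan, they have the opposite effect.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A Two-Scale Model}\label{sec:twoscale}
Throughout this section, $m=2$. We first describe a discrete decision problem, and then construct scheduling instances whose optimal cost contains its value.

\subsection{The Limit Problem}\label{subsec:limit}
The data are an integer $n\ge1$, a finite set $I$, and rational numbers
\begin{equation}\label{data}
p_j\ge1\ \hbox{and}\ r_j\quad(j\in I),\qquad H_1,\dots,H_n,\qquad\theta_0=0\ \hbox{and}\ \theta_1,\dots,\theta_n\ge0.
\end{equation}
We regard $I$ as disjoint from $\{0,\dots,n\}$, and reserve the letter $j$ for its elements. Set
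\[
s_i:=n+1-i\quad\hbox{and}\quad\Phi(S):=\frac12\Big(p(S)^2+\sum_{j\in S}p_j^2\Big),\quad S\subseteq I.
\]
Observe that
\begin{equation}\label{Phi}
\Phi(S)-\Phi(S-j)=p_j\,p(S),\quad\forall j\in S.
\end{equation}
Hence, $\Phi(S)$ is the expected cost of processing $S$ consecutively on one machine, in any order, if job $j$ has both mean and weight $p_j$.

A position of the {\it limit problem} is a triple $(a,i,S)$ with $0\le a<i\le n+1$ and $S\subseteq I$. We call $i$ the {\it round} and $a$ the {\it survivor}. The initial position is $(0,1,I)$. When $i\le n$, there are two kinds of moves.
\begin{itemize}
\item {\it Serve} some $j\in S$. The position becomes $(a,i,S-j)$, at the cost
\begin{equation}\label{c}
c_j(a,i):=p_j\big(H_i+\theta_as_i2^{-s_i}-r_js_i\big).
\end{equation}
\item {\it Advance}. At no cost, the position becomes $(a,i+1,S)$ or $(i,i+1,S)$, according to an independent toss of a fair coin.
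\end{itemize}
When $i=n+1$, the process ends with the terminal cost $\frac12\Phi(S)$. Let $g(a,i,S)$ be the minimal expected total cost from $(a,i,S)$. For $i\le n$, the {\it losses} of the moves are
\begin{align*}
\lambda_j(a,i,S)&:=c_j(a,i)+g(a,i,S-j)-g(a,i,S),\\
\lambda_{\rm adv}(a,i,S)&:=\tfrac12g(a,i+1,S)+\tfrac12g(i,i+1,S)-g(a,i,S).
\end{align*}
By backward induction, all losses are nonnegative, and in each position some move has loss zero.

\subsection{Expansion of the Optimal Cost}\label{subsec:expansion}
Fix an integer $K$ that is at least $2^n$, $p(I)$, and all of $|r_j|$, $|H_i|$, and $\theta_i$. We need to control the size of all error terms, and adopt the following convention: {\it $O(x)$ denotes a quantity bounded in absolute value by $K^Cx$, where $C$ is an absolute constant}. The scale parameter $T$ is an integer, always assumed to exceed a sufficiently large absolute power of $K$.

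Define $\eta_n,\dots,\eta_1$ recursively by
\begin{equation}\label{eta}
\eta_i+\frac12\sum_{l>i}\eta_l=H_i-\theta_i\big(1-(s_i+1)2^{-s_i}\big)-\sum_{l=i}^n\theta_l\big(1-2^{-s_l}\big).
\end{equation}
The left hand side equals $\sum_{l\ge i}\eta_l-\frac12\sum_{l>i}\eta_l$, so that $\eta_i=O(1)$. The instance $\cJ_T:=\{0,\dots,n\}\cup I$ has two kinds of jobs.
\begin{itemize}
\item The {\it long} job $i\in\{0,\dots,n\}$ has rate $\nu_i$ and weight $v_i$, given by
\begin{equation}\label{long}
\nu_i:=\frac1{2T}\Big(1+\frac{\theta_i}T\Big),\qquad v_0:=2T,\qquad v_i:=2T\big(1-2^{-s_i}\big)+\eta_i\quad(i\ge1).
\end{equation}
\item The {\it short} job $j\in I$ has rate $1/p_j$ and weight $w_j:=p_j(1+r_j/T)$.
\end{itemize}
All weights are positive, as $T$ is large.

For $0\le a<i\le n+1$, let $A(a,i):=\{a\}\cup\{i,\dots,n\}$. Suppose that only these jobs are present, and that they are started in increasing order of index whenever a machine is free. Let $U(a,i)$ be the expected cost of this policy, and let $R(a,i)$ be the expected time until just one job is left. For $i\le n$, set
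\[
\Lambda(a,i):=\nu_i\big(U(a,i)-U(a,i+1)\big).
\]
Informally, inserting a short job $j$ before the long job $i$ costs the long jobs about $p_j\Lambda(a,i)$. Leaving $j$ until the end costs about $w_jR(a,i)$. The next result shows that the terms of order $T$ in these two expressions cancel.

\begin{lemma}\label{lem:price}
For $0\le a<i\le n$ and $j\in I$, we have $R(a,i)=s_iT+O(1)$ and
\begin{equation}\label{price}
p_j\Lambda(a,i)-w_jR(a,i)=c_j(a,i)+O(1/T).
\end{equation}
\end{lemma}

The proof is given in Appendix~\ref{app:price}.

\begin{remark}
The term $\theta_as_i2^{-s_i}$ in \eqref{c} is the channel through which randomness affects decisions. By memorylessness, elapsed time tells the scheduler nothing about the future. The identity of the survivor does: a slightly faster survivor makes it more attractive to postpone a short job.
\end{remark}

We can now state the key estimate. Define
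\begin{equation}\label{B}
B_T:=U(0,1)+w(I)R(0,1)+\tfrac12\Phi(I).
\end{equation}

\begin{theorem}\label{thm:expansion}
There is an absolute integer constant $C_0$ such that, for all data \eqref{data} and all integers $T\ge K^{C_0}$, the following hold.
\begin{itemize}
\item[(i)] Both $V(\cJ_T)$ and $V^\np(\cJ_T)$ differ from $B_T+g(0,1,I)$ by at most $K^{C_0}/T$.
\item[(ii)] In either model, every optimal first action consists of the long job $0$ and either the long job $1$ or a short job $j$. The corresponding move at $(0,1,I)$, namely advancing or serving $j$, has loss at most $K^{C_0}/T$.
\end{itemize}
Moreover, $\cJ_T$ and $B_T$ can be computed in time polynomial in $\log T$ and the length of the data.
\end{theorem}

The proof is given in Appendix~\ref{app:expansion}. The case $n=1$ already yields NP-hardness, and shows how the parameters $r_j$ will be used.

\begin{example}\label{eg:subset}
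Let $p_j$, $j\in I$, and $\ell$ be positive integers, and set $\gamma_j:=\ell/2+p_j/4$. Completing the square gives
\begin{equation}\label{square}
\tfrac12\Phi(S)=\tfrac14\big(p(S)-\ell\big)^2+\sum_{j\in S}p_j\gamma_j-\tfrac14\ell^2.
\end{equation}
Take $n=1$, $H_1=\theta_1=0$, and $r_j=-\gamma_j$. Then $c_j(0,1)=p_j\gamma_j$, and thus
\[
g(0,1,I)=\sum_{j\in I}p_j\gamma_j-\tfrac14\ell^2+\tfrac14\min_{S\subseteq I}\big(p(S)-\ell\big)^2.
\]
By Theorem~\ref{thm:expansion} with $T=16K^{C_0}$, the optimal cost reveals whether some subset of the $p_j$ sums to $\ell$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Hardness of the Limit Problem}\label{sec:discrete}
We now add quantifiers to Example~\ref{eg:subset}. Consider positive integers $\alpha_1,\dots,\alpha_N$, an integer $b$, and quantifiers $\mathsf Q_2,\dots,\mathsf Q_N\in\{\exists,\forall\}$. For $x_1\in\{0,1\}$, let $\Sigma(x_1)$ be the statement
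\begin{equation}\label{QSS}
\mathsf Q_2x_2\in\{0,1\}\ \cdots\ \mathsf Q_Nx_N\in\{0,1\}:\quad\sum_{h=1}^N\alpha_hx_h=b.
\end{equation}
We also set $\mathsf Q_1:=\exists$. As usual, we view \eqref{QSS} as a game, in which an existential and a universal player choose the variables in order. We need the hardness of quantified subset sum \cite{T06} in a form that keeps track of the first variable.

\begin{lemma}\label{lem:QSS}
From a quantified Boolean formula $\varphi(x_1)$ with no free variable other than $x_1$, one can compute in polynomial time a statement \eqref{QSS} and a bijection $\pi$ of $\{0,1\}$ such that $\Sigma(\xi)$ is equivalent to $\varphi(\pi(\xi))$, for $\xi=0,1$.
\end{lemma}

For completeness, a proof is included in Appendix~\ref{app:QSS}.

\subsection{Encoding Quantified Subset Sum}\label{subsec:encoding}
Given \eqref{QSS}, we choose the data \eqref{data} in three steps.

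\medskip\noindent{\bf Sizes.}
Label the elements of $I$ by $j=1,\dots,2N$. With $M:=1+|b|+\sum_h\alpha_h$, define
\[
p_{2h-1}:=3^hM,\qquad p_{2h}:=3^hM+\alpha_h,\qquad\ell:=M\sum_{h=1}^N3^h+b,\qquad P:=p(I).
\]
The $p_j$ are strictly increasing integers, and $0<\ell\le P$. For any $S\subseteq I$,
\[
p(S)-\ell=M\sum_{h=1}^N\big(|S\cap\{2h-1,2h\}|-1\big)3^h+\Big(\sum_{h:\,2h\in S}\alpha_h-b\Big).
\]
The last bracket has absolute value less than $M$. By uniqueness of balanced ternary expansions,
\begin{equation}\label{digits}
p(S)=\ell\iff|S\cap\{2h-1,2h\}|=1\ \hbox{for all $h$, and}\ \sum_{h:\,2h\in S}\alpha_h=b.
\end{equation}
Call $j$ {\it universal} if $j=2h-1$ with $\mathsf Q_h=\forall$, and {\it existential} otherwise.

\medskip\noindent{\bf Rounds and marks.}
Let $\Delta:=2\lceil\log_2(128N^2P^24^N)\rceil$, and define
\[
i_j:=1+(j-1)\Delta,\qquad n:=i_{2N},\qquad\beta:=\frac1{16n},\qquad\delta:=\beta4^{-N}.
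\]
We call $i_j$ the {\it own round} of $j$. Since $n\le2N\Delta$ and $\Delta\le2^{\Delta/2}$,
\begin{equation}\label{spacing}
2N2^{-\Delta}P^2\le\delta/2.
\end{equation}
A long job $l$ is {\it marked} if $l=i_j-1$ for some universal $j$. Set $\theta_l:=2^n$ if $l$ is marked, and $\theta_l:=0$ otherwise. As $j=1$ is existential, $\theta_0=0$.

\medskip\noindent{\bf Costs.}
Let $\gamma_j:=\ell/2+p_j/4$ and $f_j(s):=\gamma_j+r_js$, where
\[
r_{2N}:=0,\qquad r_j:=r_{j+1}+\frac{p_{j+1}-p_j}{4(s_{i_j}-1/2)}\quad(j<2N).
\]
Then $r_j-r_{j+1}\ge4\beta$ and $f_j(s)-f_{j+1}(s)=(r_j-r_{j+1})(s-s_{i_j}+1/2)$. This difference is at least $2\beta$ for $s\ge s_{i_j}$, and at most $-2\beta$ for $s\le s_{i_j}-1$. As $s_{i_j}$ is strictly decreasing in $j$,
\begin{equation}\label{envelope}
f_j(s_{i_j})\ge f_{j'}(s_{i_j})+2\beta,\quad\forall j'\ne j.
\end{equation}
Finally, set
\[
H_i:=\max_{j\in I}f_j(s_i)+
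\begin{cases}
-\beta,&\hbox{if $i$ is the own round of a universal job},\\
0,&\hbox{if $i$ is the own round of an existential job},\\
\beta,&\hbox{otherwise}.
\end{cases}
\]
All these data can be computed in polynomial time, and we can choose $K$ with polynomially many digits.

\medskip
By \eqref{c}, we have $c_j(a,i)=p_j(\gamma_j+e_j(a,i))$, where $e_j(a,i):=H_i+\theta_as_i2^{-s_i}-f_j(s_i)$. If $a$ is marked, then $\theta_as_i2^{-s_i}\ge1\ge2\beta$. Together with \eqref{envelope}, this yields
\begin{equation}\label{excess}
e_j(a,i)\
\begin{cases}
=-\beta,&\hbox{if $i=i_j$, $a$ is unmarked, and $j$ is universal},\\
=0,&\hbox{if $i=i_j$, $a$ is unmarked, and $j$ is existential},\\
\ge\beta,&\hbox{in all other cases}.
\end{cases}
\end{equation}

A {\it strategy} for the limit problem chooses each move as a deterministic function of the history. The sequence of survivors depends only on the tosses. Let $\chi_j:=1$ if $j$ is universal and the survivor in round $i_j$ is unmarked, and let $\chi_j:=0$ otherwise. For $1\le l<i$, the survivor in round $i$ is $l$ with probability $2^{l-i}$. Thus
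\[
G:=\sum_{j\in I}p_j\gamma_j-\tfrac14\ell^2-\beta\sum_{j\in I}p_j\E[\chi_j]
\]
does not depend on the strategy, and can be computed in polynomial time. For a play of the limit problem, define $x_h:=1$ if job $2h-1$ is served in its own round, and $x_h:=0$ otherwise. Since $i_1=1$, the value of $x_1$ is determined by the strategy alone.

\begin{proposition}\label{prop:gap}
Let $\xi\in\{0,1\}$.
\begin{itemize}
\item[(i)] If $\Sigma(\xi)$ is true, then some strategy has expected cost at most $G+\delta/2$.
\item[(ii)] If $\Sigma(\xi)$ is false, then every strategy with $x_1=\xi$ has expected cost at least $G+\delta$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $S$ be the set of jobs that are never served. Put $\hat e_j:=0$ for $j\in S$, and $\hat e_j:=e_j(a,i)$ if $j$ is served in round $i$ with survivor $a$. By \eqref{square}, the expected cost of a strategy is $G+\E[Z]$, where
\begin{equation}\label{Z}
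Z:=\tfrac14\big(p(S)-\ell\big)^2+\sum_{j\in I}p_j\big(\hat e_j+\beta\chi_j\big).
\end{equation}
By \eqref{excess} and integrality, each term in \eqref{Z} is either zero or at least $\beta$. Moreover, $Z=0$ if and only if
\begin{itemize}
\item[(a)] every served job is served in its own round, with an unmarked survivor;
\item[(b)] every job $j$ with $\chi_j=1$ is served;
\item[(c)] $p(S)=\ell$.
\end{itemize}

(i) Fix a winning strategy for the existential player in \eqref{QSS} that begins with $x_1=\xi$. We serve each $j$ only in its own round, and only if the survivor is unmarked. Subject to this, we serve $j$ exactly in the following three cases: $j$ is universal; $j=2h-1$ is existential and the winning strategy prescribes $x_h=1$; $j=2h$ and job $2h-1$ was not served. Then (a) and (b) always hold, so that $Z\le P^2$.

Suppose that the survivor is unmarked in the own round of every existential job. Then $(x_1,\dots,x_N)$ follows the winning strategy, exactly one job of each pair is served, and $2h\in S$ if and only if $x_h=1$. By \eqref{digits}, (c) holds and $Z=0$. Now, if $j$ is existential, no job in $\{i_j-\Delta,\dots,i_j-1\}$ is marked. A marked survivor in round $i_j$ must therefore have been retained in each of the preceding $\Delta$ tosses, which has probability at most $2^{-\Delta}$. Hence $\E[Z]\le2N2^{-\Delta}P^2\le\delta/2$, by \eqref{spacing}.

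(ii) Fix a strategy with $x_1=\xi$, and a winning strategy for the universal player in $\Sigma(\xi)$. Let $j=2h-1$ be universal. The values $x_1,\dots,x_{h-1}$ are determined before round $i_j-2$ begins, and so is the value $y_h$ with which the universal player answers them. Conditionally on the history up to that point, the survivor in round $i_j$ is the marked job $i_j-1$ with probability $1/2$. It is the unmarked job $i_j-2$ with probability $1/4$. Thus $\chi_j=y_h$ with conditional probability at least $1/4$.

It follows that, with probability at least $4^{-N}$, we have $\chi_{2h-1}=y_h$ whenever $\mathsf Q_h=\forall$. We claim that $Z>0$ on this event. Otherwise, (a) and (b) give $x_h=\chi_{2h-1}=y_h$ for all such $h$, while (c) and \eqref{digits} give $\sum_h\alpha_hx_h=b$. This contradicts the choice of the universal player's strategy. Hence $\E[Z]\ge\beta4^{-N}=\delta$.
\end{proof}

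\subsection{Proofs of the Main Results}\label{subsec:proofs}
To pass from two machines to $m$, we occupy the other machines with very long and heavy jobs. A similar use of blocking jobs appears in \cite{MPUZ26}. Below, a subscript indicates the number of machines.

\begin{lemma}\label{lem:padding}
Given an instance $\cJ$, let $W:=w(\cJ)$, $L:=\sum_{j\in\cJ}1/\mu_j$, and $0<\eps\le1/(mL)$. Form $\cJ'$ by adding $m-2$ jobs of weight $W$ and rate $\eps$. Then
\[
V_2(\cJ)-m\eps L^2W\le V_m(\cJ')-\frac{(m-2)W}\eps\le V_m^\np(\cJ')-\frac{(m-2)W}\eps\le V_2^\np(\cJ).
\]
\end{lemma}

The proof is given in Appendix~\ref{app:padding}.

\begin{proof}[Proof of Theorem~\ref{thm:value}]
We first show membership in \PSPACE. After rescaling, all rates and weights are integers. Let $\Pi$ be the product of $\mu(J)$ over all $J\subseteq\cJ$ with $1\le|J|\le m$. As $m$ is fixed, $\Pi$ has polynomially many digits. By induction in \eqref{Bellman} and \eqref{Bellman np}, $\Pi^{|X|}V(X)$ and $\Pi^{|X|}V^\np(X,Y)$ are integers with polynomially many digits. Both recursions have depth $|\cJ|$, and can thus be evaluated depth-first in polynomial space.

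For hardness, let $F$ be a closed quantified Boolean formula. Apply Lemma~\ref{lem:QSS} to $\varphi(x_1):=F$, and take the data of Section~\ref{subsec:encoding}. Set $T:=16K^{C_0}/\delta$, which is an integer with polynomially many digits. By Proposition~\ref{prop:gap} and Theorem~\ref{thm:expansion}(i),
\begin{align*}
V_2^\np(\cJ_T)&\le B_T+G+\tfrac9{16}\delta,\quad\hbox{if $F$ is true};\\
V_2(\cJ_T)&\ge B_T+G+\tfrac{15}{16}\delta,\quad\hbox{if $F$ is false}.
\end{align*}
As $V\le V^\np$, the threshold $z:=B_T+G+\frac34\delta$ separates the two cases in both models. For $m>2$, apply Lemma~\ref{lem:padding} to $\cJ_T$ with $\eps:=\delta/(16mL^2W)$, and add $(m-2)W/\eps$ to $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:action}]
Given $F$, apply Lemma~\ref{lem:QSS} to $\varphi(x_1):=(x_1\wedge F)\vee(\neg x_1\wedge\neg F)$. There is exactly one $\xi^*$ for which $\Sigma(\xi^*)$ is true, and $\pi(\xi^*)$ is the truth value of $F$. Construct $\cJ_T$ as above, and consider an optimal first action in either model. By Theorem~\ref{thm:expansion}(ii), it corresponds to a move with loss at most $\delta/16$.

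Consider the strategy that makes this move and then continues optimally. By Proposition~\ref{prop:gap}(i), its expected cost is less than $G+\delta$. By Proposition~\ref{prop:gap}(ii), it therefore has $x_1=\xi^*$. Its first move cannot be to serve a job $j\ne1$, since this would force $Z\ge\beta\ge\delta$ in \eqref{Z}. Hence, the first move is to serve the short job $1$ if $\xi^*=1$, and to advance if $\xi^*=0$. This determines the optimal first action in each case.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Conclusions}\label{sec:conclusions}
We have shown that scheduling weighted exponential jobs is \PSPACE-complete as soon as there are two machines. Unless $\mathrm P=\PSPACE$, the efficient solutions for one machine and for equal weights thus have no common extension. No precedence constraints, release dates, or deadlines are needed for this conclusion, and preemption does not affect it.

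Our results concern exact optimization. The reduction uses numbers of exponential magnitude, and the relative gap that it creates is exponentially small. It does not rule out a fully polynomial approximation scheme, and it leaves open the complexity of the problem when rates and weights are written in unary. Since the limit problem has a single quadratic term, a strong hardness result would seem to require a different construction.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\appendix
\section{Proofs for Section~\ref{sec:twoscale}}

\subsection{Proof of Lemma~\ref{lem:price}}\label{app:price}
Consider the policy that defines $U(a,i)$. For $i\le k\le n$, let round $k$ be the period from the start of job $k$ to the next completion. Let $t_k(a,i)$ be its expected length, and set $\bar v_k:=\sum_{l>k}v_l$. Then
\begin{equation}\label{UR}
R(a,i)=\sum_{k=i}^nt_k(a,i),\qquad U(a,i)=\sum_{k\in A(a,i)}\frac{v_k}{\nu_k}+\sum_{k=i}^n\bar v_k\,t_k(a,i).
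\end{equation}
Suppose that $l$ is the other job in process in round $k$. The expected length of the round, and the probability that $k$ finishes first, are respectively
\begin{equation}\label{race}
\frac1{\nu_l+\nu_k}=T-\frac{\theta_l+\theta_k}2+O(1/T)\quad\hbox{and}\quad
\frac{\nu_k}{\nu_l+\nu_k}=\frac12+\frac{\theta_k-\theta_l}{4T}+O(1/T^2).
\end{equation}
Up to an error $O(1/T)$, the other job is therefore $a$ with probability $2^{i-k}$, and $l\in\{i,\dots,k-1\}$ with probability $2^{l-k}$. The leading term $T$ in \eqref{race} does not depend on $l$, so that
\begin{equation}\label{t}
t_k(a,i)=T-\frac12\Big(\theta_k+2^{i-k}\theta_a+\sum_{l=i}^{k-1}2^{l-k}\theta_l\Big)+O(1/T).
\end{equation}
Summing over $k$ gives
\begin{equation}\label{R}
R(a,i)=s_iT-\theta_a\big(1-2^{-s_i}\big)-\sum_{l=i}^n\theta_l\big(1-2^{-s_l}\big)+O(1/T).
\end{equation}

Next, let $q:=\nu_i/(\nu_a+\nu_i)$. For $k>i$, we have $t_k(a,i)=q\,t_k(a,i+1)+(1-q)\,t_k(i,i+1)$. It follows from \eqref{UR} that
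\[
\Lambda(a,i)=v_i+q\bar v_i+\nu_i(1-q)\sum_{k>i}\bar v_k\big(t_k(i,i+1)-t_k(a,i+1)\big).
\]
By \eqref{t}, the last bracket equals $2^{i-k}(\theta_a-\theta_i)+O(1/T)$. Also, $\nu_i(1-q)=1/(4T)+O(1/T^2)$ and $\bar v_k=O(T)$. Using \eqref{race} for $q$, we obtain
\begin{equation}\label{Lambda}
\Lambda(a,i)=v_i+\frac12\bar v_i+\frac{\theta_i-\theta_a}{4T}\Big(\bar v_i-\sum_{k>i}2^{i-k}\bar v_k\Big)+O(1/T).
\end{equation}
We now insert the weights \eqref{long}. Writing $s=s_i$, we have
\[
2(1-2^{-s})+\sum_{d=1}^{s-1}(1-2^{-d})=s,\quad\hbox{and thus}\quad v_i+\frac12\bar v_i=sT+\eta_i+\frac12\sum_{l>i}\eta_l.
\]
Furthermore,
\begin{align*}
\bar v_i-\sum_{k>i}2^{i-k}\bar v_k=\sum_{l>i}2^{i+1-l}v_l
&=2T\sum_{d=1}^{s-1}2^{1-d}\big(1-2^{d-s}\big)+O(1)\\
&=4T\big(1-(s+1)2^{-s}\big)+O(1).
\end{align*}
Substitute these into \eqref{Lambda} and subtract \eqref{R}. In view of \eqref{eta}, the result is
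\[
\Lambda(a,i)-R(a,i)=H_i+\theta_as2^{-s}+O(1/T).
\]
Since $w_jR(a,i)=p_jR(a,i)+p_jr_js+O(1/T)$, \eqref{price} follows.

\subsection{Proof of Theorem~\ref{thm:expansion}}\label{app:expansion}
Call a state {\it regular} if it has the form $X=A(a,i)\cup S$ with $0\le a<i\le n+1$ and $S\subseteq I$. This representation is unique. A regular state is {\it active} if $i\le n$, and {\it terminal} if $i=n+1$. Define
\begin{equation}\label{Psi}
\Psi(X):=U(a,i)+w(S)R(a,i)+\tfrac12\Phi(S)+g(a,i,S)
\end{equation}
on regular states, and $\Psi:=V$ on all other states. Note that $g=O(1)$ and $\Psi(\cJ_T)=B_T+g(0,1,I)$. At a terminal state, $\Psi(X)=v_a/\nu_a+\Phi(S)$.

\medskip\noindent{\bf Step 1: A rough bound in every state.}
Let $v^0_0:=2T$ and $v^0_i:=2T(1-2^{-s_i})$ for $1\le i\le n$. These numbers are at least $T$, and they decrease in steps of at least $\kappa:=2^{1-n}T$. Given a state $X$, let $u_1>u_2>\cdots$ be the values $v^0_k$ of its long jobs. Define
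\[
U^0(X):=T\Big(2u_1+\sum_{e\ge2}e\,u_e\Big),
\]
with $U^0(X):=0$ if $X$ has no long job. Removing the $e$-th long job lowers $U^0$ by $2Td_e$, where
\[
d_1=u_1+\frac12\sum_{f\ge3}u_f,\qquad d_e=\frac12\Big(e\,u_e+\sum_{f>e}u_f\Big)\quad(e\ge2).
\]
In particular, $d_1-d_2=u_1-u_2$, and $d_e-d_{e+1}=\frac e2(u_e-u_{e+1})$ for $e\ge2$. Whenever the terms are defined, we thus have
\begin{equation}\label{d}
d_1+d_2=\sum_eu_e,\qquad d_e-d_{e+1}\ge\kappa,\qquad d_e\ge T\ge\kappa.
\end{equation}
Now, $D_kU^0=d_e+O(1)$ if $k$ is the $e$-th long job, while $D_jU^0=0$ for short $j$. By \eqref{d}, or by $d_1=u_1$ if there is just one long job, $\cR U^0(X,J)\ge-O(1)$ for all $J$. This residual is nonnegative if $J$ contains no long job. Hence, \eqref{Dynkin} and \eqref{time} give
\begin{equation}\label{rough}
V(X)\ge U^0(X)-O(T),\quad\hbox{for all $X$}.
\end{equation}
On the other hand, \eqref{UR} and \eqref{t} imply
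\begin{equation}\label{rough'}
\Psi(X)=U^0(X)+O(T),\quad\hbox{for regular $X$}.
\end{equation}

\medskip\noindent{\bf Step 2: Terminal states.}
We claim that $V\ge\Psi-O(1/T)$ at terminal states. Fix $a$. On the subsets of $\{a\}\cup I$, let $\Psi'$ equal $\Psi$ if $a$ is unfinished, and $0$ otherwise. Its residual is nonnegative once $a$ is finished. At $X=\{a\}\cup S$, we have $D_a\Psi'=v_a+\nu_a\Phi(S)$ and, by \eqref{Phi}, $D_j\Psi'=p(S)$ for $j\in S$. There are three cases.
\begin{itemize}
\item If $J=\{a,j\}$, the residual is $w(S)-p(S)-\nu_a\Phi(S)=O(1/T)$.
\item If $J=\{a\}$, it is $w(S)-\nu_a\Phi(S)\ge\frac12p(S)-\nu_ap(S)^2\ge0$.
\item If $a\notin J$, it is at least $v_a-2p(S)\ge0$.
\end{itemize}
By \eqref{time}, the expected time spent in the first case is at most $p(I)$. The claim now follows from \eqref{Dynkin}.

\medskip\noindent{\bf Step 3: Residuals at active states.}
Let $X=A(a,i)\cup S$ with $i\le n$, and let $j\in S$. We claim that
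\begin{align}
\cR\Psi(X,\{a,i\})&=\lambda_{\rm adv}(a,i,S)/T+O(1/T^2),\label{res1}\\
\cR\Psi(X,\{a,j\})&=\lambda_j(a,i,S)/p_j+O(1/T),\label{res2}\\
\cR\Psi(X,J)&\ge\kappa/2,\quad\hbox{for every $J$ not of these two forms}.\label{res3}
\end{align}

The completion of $a$ leads to $A(i,i+1)\cup S$, and that of $i$ leads to $A(a,i+1)\cup S$. Conditioning on the first completion in the definitions of $U$ and $R$ gives $D_aU+D_iU=v(A(a,i))$ and $D_aR+D_iR=1$. As $w(X)=v(A(a,i))+w(S)$, it follows that
\[
\cR\Psi(X,\{a,i\})=\nu_a\big(g(i,i+1,S)-g(a,i,S)\big)+\nu_i\big(g(a,i+1,S)-g(a,i,S)\big).
\]
Both rates equal $1/(2T)+O(1/T^2)$, which proves \eqref{res1}.

Next, $R(a,i)-R(a,i+1)=T+O(1)$ by Lemma~\ref{lem:price} and $R(a,n+1)=0$. Using this and \eqref{Phi}, we get
\begin{align*}
D_i\Psi(X)&=\Lambda(a,i)+\tfrac12p(S)+O(1/T),\\
D_j\Psi(X)&=\frac{w_jR(a,i)+g(a,i,S)-g(a,i,S-j)}{p_j}+\tfrac12p(S).
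\end{align*}
The terms $\frac12p(S)$ cancel, and \eqref{price} yields
\begin{equation}\label{difference}
D_i\Psi(X)-D_j\Psi(X)=\lambda_j(a,i,S)/p_j+O(1/T).
\end{equation}
The left hand side equals $\cR\Psi(X,\{a,j\})-\cR\Psi(X,\{a,i\})$. Since \eqref{res1} is $O(1/T)$, we obtain \eqref{res2}.

For \eqref{res3}, note that $w(X)=d_1+d_2+O(1)$. By \eqref{rough}, \eqref{rough'}, and \eqref{difference},
\[
D_a\Psi=d_1+O(1),\qquad D_i\Psi=d_2+O(1),\qquad D_j\Psi=d_2+O(1),\qquad D_k\Psi\le d_3+O(1),
\]
for all $j\in S$ and all long jobs $k>i$. A set $J$ as in \eqref{res3} either omits $a$, or equals $\{a\}$, or equals $\{a,k\}$ with $k>i$. In each case, \eqref{d} gives $\cR\Psi(X,J)\ge\kappa-O(1)$. As $\kappa\ge T/K$ and $T$ is large, \eqref{res3} follows.

\medskip\noindent{\bf Step 4: The lower bound.}
Start from an active state $X$ and follow an optimal preemptive policy. Let $\sigma$ be the first time at which the state is not active. Then $V(X)=\E[\int_0^\sigma w(X_t)\,dt+V(X_\sigma)]$. By Step 2 and the definition of $\Psi$, we have $V(X_\sigma)\ge\Psi(X_\sigma)-O(1/T)$. As the losses are nonnegative, Step 3 shows that, for almost every $t<\sigma$,
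\[
\cR\Psi(X_t,J_t)\ge-O(1/T^2)\,1_{\{J_t\ {\rm contains\ a\ long\ job}\}}-O(1/T)\,1_{\{J_t\ {\rm contains\ a\ short\ job}\}}.
\]
By \eqref{time}, the expected integrals of the two indicators are $O(T)$ and $O(1)$, respectively. Thus, \eqref{Dynkin} gives
\begin{equation}\label{lower}
V(X)\ge\Psi(X)-O(1/T).
\end{equation}
This bound now holds in every state, active or not.

\medskip\noindent{\bf Step 5: The upper bound.}
Fix a move with loss zero in each position, and consider the following policy. In an active state $A(a,i)\cup S$, one machine processes $a$. If the other machine is already processing a short job, it continues to do so. Otherwise, it starts $j$ if the chosen move is to serve $j$, and it starts $i$ if the move is to advance. Once a terminal state is reached, one machine processes the last long job. The other processes the remaining short jobs consecutively, beginning with the one in process, if any.

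If two long jobs are in process and one of them finishes, the other is the new survivor. If the survivor finishes while a short job is in process, the new survivor is started on the machine just freed. Hence, this policy is nonpreemptive, and its state is active until it becomes terminal. From that time on, the expected cost is $v_a/\nu_a+\Phi(S)+O(1/T)$, that is, $\Psi+O(1/T)$.

Before that time, the residual is $O(1/T^2)$ while two long jobs are in process, by \eqref{res1}. Suppose that a short job $j$ is in process. By \eqref{res2}, the residual is $O(1/T)$ as long as no long job has finished since $j$ was started, and $O(1)$ afterwards. The probability that a long job finishes while $j$ is in process is at most $p_j\max_k\nu_k=O(1/T)$. In that event, the remaining processing time of $j$ has mean $p_j$. Thus, by \eqref{time}, the expected integral of the residual is $O(1/T)$. We conclude from \eqref{Dynkin} that
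\begin{equation}\label{upper}
V^\np(\cJ_T)\le\Psi(\cJ_T)+O(1/T).
\end{equation}
Together with \eqref{lower} and $V\le V^\np$, this proves (i).

\medskip\noindent{\bf Step 6: The first action.}
Let $J$ be an optimal first action. By Remark~\ref{rem:action}, \eqref{upper}, and \eqref{lower},
\[
\Psi(\cJ_T)+O(1/T)\ge\Gamma(\cJ_T,J)\ge\Psi(\cJ_T)+\frac{\cR\Psi(\cJ_T,J)}{\mu(J)}-O(1/T).
\]
Hence $\cR\Psi(\cJ_T,J)\le\mu(J)\,O(1/T)$. As $\mu(J)\le2$, this excludes the sets in \eqref{res3}. If $J$ consists of the long jobs $0$ and $1$, then $\mu(J)=O(1/T)$, and \eqref{res1} gives $\lambda_{\rm adv}(0,1,I)=O(1/T)$. If $J$ consists of $0$ and a short job $j$, then \eqref{res2} gives $\lambda_j(0,1,I)=O(1/T)$. This proves (ii).

Finally, $\cJ_T$ is given explicitly by \eqref{eta} and \eqref{long}. To compute $B_T$, use \eqref{UR}, together with $t_i(a,i)=1/(\nu_a+\nu_i)$ and the recursion for $t_k(a,i)$ in Appendix~\ref{app:price}. This recursion is linear, has depth at most $n$, and involves polynomially many rational coefficients. The $n$-th power of the product of their denominators is a common denominator for all $t_k(a,i)$. The computation therefore takes polynomial time.

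%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proofs for Section~\ref{sec:discrete}}

\subsection{Proof of Lemma~\ref{lem:QSS}}\label{app:QSS}
Put $\varphi$ in prenex form. By adding innermost existential variables for the gates of its matrix, we may assume that the matrix is a conjunction of clauses with three literals each. This preserves the truth value for each $x_1$. Represent the literal $\neg x$ by $1-x$. A clause with literals $l_1,l_2,l_3$ holds if and only if
\[
l_1+l_2+l_3+y+y'-3=0\quad\hbox{for some}\ y,y'\in\{0,1\}.
\]
Introduce fresh innermost existential variables $y,y'$ for each clause, and denote the resulting left hand sides by $E_1,\dots,E_k$. Also let $E_0:=x_1+y_0-1$, with one more such variable $y_0$. The $E_c$ are integers with $|E_c|\le3$, so they all vanish if and only if $\sum_{c=0}^k4^cE_c=0$.

This is a single linear equation with integer coefficients. The coefficient of $x_1$ is congruent to $1$ modulo $4$, and is thus nonzero. Delete the variables with coefficient zero, and replace $x$ by $1-x$ for each variable $x$ with a negative coefficient. The result has the form \eqref{QSS}, and $\pi$ records whether $x_1$ was replaced.

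\subsection{Proof of Lemma~\ref{lem:padding}}\label{app:padding}
The middle inequality is clear, and the last one follows by giving each new job its own machine. For the first, let $\rho:=1-m\eps L\in[0,1]$. In a state with $k$ unfinished new jobs and a set $X$ of unfinished old jobs, define
\[
\Psi:=kW/\eps+\rho\,V_2(X)\,1_{\{k=m-2\}}.
\]
If $k<m-2$, the residual of $\Psi$ is nonnegative. Suppose that $k=m-2$, and that exactly $e$ of the new jobs are not in process. Then at most $2+e$ old jobs are in process. By \eqref{Bellman}, the sum of $D_jV_2(X)$ over any one or two jobs is at most $w(X)\le W$. Its sum over the old jobs in process is therefore at most $w(X)+eW$. It follows that
\[
\cR\Psi\ge eW+w(X)-\rho\big(w(X)+eW\big)-m\eps V_2(X)\ge m\eps\big(Lw(X)-V_2(X)\big)\ge0,
\]
where the last inequality holds because the jobs of $X$ can be processed consecutively. By \eqref{Dynkin}, $V_m(\cJ')\ge(m-2)W/\eps+\rho V_2(\cJ)$. Since $V_2(\cJ)\le LW$, the first inequality follows.

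%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
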